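\documentclass{amsart}
\usepackage{amssymb,amsmath,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Ric}{Ric}

\title{Complete K\"ahler metrics on $\mathbb{C}^n$ with prescribed Ricci current}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Every closed semipositive $(1,1)$-form on $\C^n$ of mass less than one is the Ricci form of a complete K\"ahler metric with Euclidean volume growth. Nothing is assumed about its behaviour at infinity, and the bound is sharp. Under a stability condition at infinity the mass can be any number less than $n$. The construction also applies to currents, and gives complete Ricci-flat metrics with cone singularities along arbitrarily singular hypersurfaces.
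\end{abstract}
\maketitle

\section{Introduction}

Let $\rho=dd^c\psi$ be a closed positive $(1,1)$-current on $\C^n$, where $dd^c=i\partial\bar\partial$. Its \emph{mass} is
\[
\gamma=\lim_{R\to\infty}\frac{\av_{|z|=R}\psi}{\log R^2},
\]
where $\av$ denotes the mean value. We assume that $\gamma$ is finite. By Lelong's theorem we can then choose $\psi\le\gamma\log(1+|z|^2)+C$, and we do so. For example, if $P$ is a polynomial then $(1-\beta)dd^c\log|P|^2$ has mass $(1-\beta)\deg P$.

The K\"ahler form $dd^cu$ has Ricci current $\rho$ if
\begin{equation}\label{MA}
\MA(u):=\det(u_{i\bar j})=e^{-\psi}.
\end{equation}
A \emph{complete solution} is a locally bounded plurisubharmonic (psh) function $u$ on $\C^n$ which solves \eqref{MA} in the sense of Bedford--Taylor, is smooth on every open set where $\rho$ is smooth, and is such that $dd^cu$ dominates a complete Hermitian metric. If $\rho$ is smooth, this gives a complete K\"ahler metric with Ricci form $\rho$. We then write $\Theta$ for its asymptotic volume ratio, the limit as $R\to\infty$ of the volume of a geodesic ball of radius $R$ divided by that of a Euclidean one.

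\begin{theorem}\label{thm1}
If $\gamma<1$, then \eqref{MA} has a complete solution. If $\rho$ is smooth, the solution can be chosen with $\Theta=1-\gamma$.
\end{theorem}

Larger masses require a condition at infinity. Let $0<\gamma<k\le n$ with $k$ an integer, and let $\Pi$ be a $k$-dimensional linear subspace. Take linear coordinates $(x,y)\in\C^k\times\C^{n-k}$ with $\Pi=\{y=0\}$, write $\B$ for the unit ball of $\C^n$, and put
\[
\kappa=k-\gamma,\qquad c=\kappa/k,\qquad b=(1+c)/2 .
\]
A linear map $A(x,y)=(Rx,By)$ with $R\ge1$ is \emph{admissible} if the singular values of $B$ lie in $[1,R^b]$. When $k=n$ it is just a dilation. Set
\[
\psi_A=\psi\circ A-\av_{\B}(\psi\circ A).
\]
A \emph{tangent potential} is an $L^1_{loc}$ limit of functions $\psi_A$ with $A$ admissible and $R\to\infty$. For almost every $\Pi$, all tangent potentials are \emph{homogeneous} (Lemma \ref{tangent}). This means that they have the form $h=\gamma\log|x|^2+\hat h$, with $\hat h$ a function of $[x]\in\PP^{k-1}$.

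On $\PP^{k-1}$ let $\omega_{FS}=dd^c\log|x|^2$, let $\sigma$ be the invariant probability measure, and let $E$ be the Aubin--Mabuchi energy, normalized by $E(t)=t$ for constants. We say that $\rho$ is \emph{stable along} $\Pi$ if its tangent potentials are homogeneous and there are $s>1$ and $\Lambda$ such that each of them satisfies
\begin{equation}\label{MT}
\int_{\PP^{k-1}}e^{-s\left(\kappa(\varphi-E(\varphi))+\hat h\right)}d\sigma\le\Lambda
\quad\text{for all smooth $\varphi$ with }\omega_\varphi=\omega_{FS}+dd^c\varphi>0.
\end{equation}
In Section \ref{cones} we attach to each such $h$ the potential $V_h$ of a K\"ahler cone with $\MA(V_h)=e^{-h}$.

\begin{theorem}\label{thm2}
Suppose that $0<\gamma<k\le n$ and that $\rho$ is stable along a $k$-plane. Then \eqref{MA} has a complete solution $u$ with the following properties.
\begin{itemize}
\item There are admissible maps $A_j$ with $R_j\to\infty$, constants $t_j>0$, pluriharmonic polynomials $q_j$ and homogeneous potentials $h_j$ such that $\psi_{A_j}-h_j\to0$ in $L^1(\B)$ and $t_j\,u\circ A_j-q_j-V_{h_j}\to0$ uniformly on $\B$.
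\item If $\rho$ is smooth, then $\Theta=(1-\gamma/k)^k$.
\end{itemize}
\end{theorem}

The bound $\gamma<k$ is sharp for every $k$. In particular the bound in Theorem \ref{thm1} is sharp in every dimension.

\begin{theorem}\label{thm3}
Let $1\le k\le n$ and $\gamma>0$. Let $\psi$ be a smooth psh function of $x\in\C^k$ such that $\psi-\gamma\log(1+|x|^2)$ is bounded. Then $dd^c\psi$ is the Ricci form of a complete K\"ahler metric on $\C^n$ with Euclidean volume growth if and only if $\gamma<k$.
\end{theorem}

For divisors we obtain the following.

\begin{corollary}\label{cor}
Let $\psi=\sum_l(1-\beta_l)\log|P_l|^2$, where the $P_l$ are finitely many pairwise non-proportional irreducible polynomials and $0<\beta_l<1$. Let $h$ be the same sum formed with the top degree parts of the $P_l$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\gamma<1$;
\item[(b)] $n\geq2$, $\gamma<2$, and every irreducible component of the divisor of $h$ has coefficient less than $\gamma/2$;
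\item[(c)] $\gamma<k$, and the restriction of $h$ to some $k$-plane satisfies \eqref{MT} for some $s>1$ and $\Lambda$.
\end{enumerate}
Then there is a complete solution which is a smooth Ricci-flat K\"ahler metric off $\{\prod P_l=0\}$. Near any point where this hypersurface has simple normal crossings, it is uniformly equivalent to the flat model with cone angles $2\pi\beta_l$.
\end{corollary}

We add some comments on these statements.
\begin{enumerate}
\item For a single $h$, inequality \eqref{MT} expresses the coercivity of the twisted Ding functional. For a divisor this is uniform K-stability of the log Fano pair at infinity \cite{BBJ}. We do not use that equivalence. Proposition \ref{criterion} shows that $\rho$ is stable as soon as the tangent potentials are homogeneous and the Lelong numbers of the functions $\hat h$ are less than $\gamma/k$. For $k=2$ this is the condition of Troyanov \cite{Tr} and Luo--Tian \cite{LT}. For $k=1$ it is empty, which is why Theorem \ref{thm1} holds.
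\item Tangent potentials need not be unique \cite{Ki}. We assume neither that the $\psi_A$ converge nor that they approach their limit set at any rate. The tangent potentials may have non-algebraic singularities.
\item De Borbon \cite{dB} solved \eqref{MA} for $\psi=(1-\beta)\log|P|^2$ on $\C^2$, when $\{P=0\}$ is a smooth curve of degree $d$ with $d$ distinct asymptotic directions and $(d-2)/d<\beta<1$. For $d\ge3$ this is a case of Corollary \ref{cor}(b), and $V_h$ is his polyhedral cone. Part (b) allows, in the same range of angles and in every dimension, any singular hypersurface whose top degree part has no factor of multiplicity $\ge d/2$. Part (a) allows every hypersurface when $\beta>1-1/d$. In that range it gives his curves a second complete Ricci-flat metric, modelled at infinity on the product of a two-dimensional cone with $\C$.
\item We do not obtain the decay rate or the H\"older regularity along the curve proved in \cite{dB}, nor the polystable case $d=2$. We do not claim that stability is necessary in general.
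\end{enumerate}

Our motivation is the non-compact Calabi problem: which forms are Ricci forms of complete K\"ahler metrics? On $\C$ equation \eqref{MA} gives the metric explicitly, and $\gamma<1$ is the classical condition for completeness with quadratic area growth (Cohn-Vossen, Huber \cite{Hu}). In higher dimensions, the existence theorems with Euclidean volume growth that we know of prescribe the asymptotics of the data. Tian--Yau \cite{TY} take a form which is smooth on a compactification, together with a twisted K\"ahler--Einstein metric on the divisor at infinity; see also \cite{BK}. The results of \cite{Jo,CH,dB} start from a model metric whose error decays polynomially. Ricci-flat metrics on $\C^n$ asymptotic to singular product cones were found in \cite{YL,CR,Sz}. Dai--Zhang \cite{DZ} construct metrics on $\C^n$ with $\Ric\ge0$ and a prescribed family of smooth cones at infinity, but their Ricci form is an output of the construction. The closest work is that of J. Liu \cite{Liu}, who constructs Ricci-flat metrics on smooth models of affine varieties that degenerate algebraically to a fixed, possibly singular, Calabi--Yau cone. There is no boundary divisor or prescribed Ricci form there.

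\subsection*{Outline of the proof and content of the paper}
Without a rate of convergence there is no approximate solution to perturb. Instead we solve Dirichlet problems on large ellipsoids and propagate closeness to a cone inwards, one scale at a time. At each step we subtract a pluriharmonic function and correct the ellipsoid. The outermost ellipsoid is chosen so that the corrections stay under control.

Harmonic corrections of this kind are due to Chiu--Sz\'ekelyhidi \cite{CS}, building on Hein--Sun \cite{HS}. Their use in an existence proof, together with the choice of the initial coordinates and a second order bound drawn from closeness of potentials, is the scheme of \cite{Liu}. The topological choice of an ellipsoid goes back to Chou--Wang \cite{CW} for the real equation. Two things are new here. First, the estimates are uniform over a compact family of cones whose Ricci currents are arbitrary, so that the cone may change from scale to scale. Second, an anisotropic blow-down in a generic direction removes all the irregularity of a current of mass less than one.

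Section \ref{cones} constructs the cones and proves a uniform spectral gap. Section \ref{resc} studies the rescalings of $\psi$. Section \ref{lin} linearizes the equation at a cone. Section \ref{est} contains the a priori estimates and the proof of Theorem \ref{thm2}. The remaining statements are proved in Section \ref{apps}.

\section{Cone metrics}\label{cones}

Fix $n,k,\gamma,s,\Lambda$. Constants $C$ depend only on these unless we say otherwise. By Jensen's inequality we may decrease $s$ so that $s\gamma<k$, and we fix $p\in(1,s)$. We write $\Delta_\omega=\tr_\omega dd^c$, and $dV$ for Lebesgue measure. Riemannian metrics are normalized so that $|z|^2$ is the potential of the Euclidean one.

Let $\cS$ be the set of homogeneous psh functions $h$ with $\av_\B h=0$ which satisfy \eqref{MT}. We assume that it is not empty. It is convex by H\"older's inequality, invariant under $U(k)$, and compact in every $L^r_{loc}$, $r<\infty$, by Fatou's lemma. Call $h$ \emph{smooth} if $\hat h$ is smooth. Averaging over $U(k)$ shows that the smooth elements are dense in $\cS$, and that $\cS$ contains an element $h_0$ with $\hat h_0$ constant. Taking $\varphi=0$ in \eqref{MT} shows that $e^{-sh}\in L^1_{loc}(\C^n)$.

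We will use the theorem of Demailly--Koll\'ar \cite{DK} in the following form.
\begin{itemize}
\item[(DK)] If psh functions $\psi_i$ converge in $L^1_{loc}$ to $h$ and $e^{-sh}\in L^1_{loc}$, then $e^{-\psi_i}\to e^{-h}$ in $L^p_{loc}$ for $1\le p<s$.
\end{itemize}

\subsection{Twisted K\"ahler--Einstein metrics on $\PP^{k-1}$}
For smooth $h\in\cS$ consider the equation
\begin{equation}\label{KE}
c^{k+1}\omega_\varphi^{k-1}=e^{-\kappa\varphi-\hat h}\omega_{FS}^{k-1}.
\end{equation}
It gives $\Ric(\omega_\varphi)=\kappa\omega_\varphi+\rho_h$, where $\rho_h=\gamma\omega_{FS}+dd^c\hat h\ge0$. If $k=1$, then $\cS=\{h_0\}$ and \eqref{KE} just determines a constant. In the rest of this subsection $k\ge2$.

\begin{lemma}\label{base}
Let $\varphi$ be a smooth solution of \eqref{KE} and $F=\omega_\varphi^{k-1}/\omega_{FS}^{k-1}$. Then
\[
|\varphi|\le C,\qquad F\ge C^{-1},\qquad \|F\|_{L^s(\sigma)}\le C,\qquad C^{-1}\omega_{FS}\le\omega_\varphi\le CF\omega_{FS}.
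\]
\end{lemma}

\begin{proof}
By Berndtsson's convexity theorem \cite{Be}, $\varphi$ minimizes the Ding functional
\[
\mathcal D(\varphi)=-E(\varphi)-\kappa^{-1}\log\int e^{-\kappa\varphi-\hat h}d\sigma .
\]
Put $\varphi_0=\varphi-\sup\varphi$. Fix $\alpha\in(0,\kappa)$ so small that $\int e^{-\alpha\varphi_0}d\sigma\le C$ for all $\omega_{FS}$-psh $\varphi_0$ with supremum zero. Let $t_3=1-1/s$, $t_1=(\kappa-t_3\alpha)/(s\kappa)$ and $t_2=1/s-t_1$. Then
\[
e^{-\kappa\varphi_0-\hat h}=\big(e^{-s(\kappa\varphi_0+\hat h)}\big)^{t_1}\big(e^{-s\hat h}\big)^{t_2}\big(e^{-\alpha\varphi_0}\big)^{t_3}.
\]
H\"older's inequality and \eqref{MT} give $\mathcal D(\varphi)\ge-(t_3\alpha/\kappa)E(\varphi_0)-C$. Since $\hat h\le C$, we have $\mathcal D(0)\le C$, so $-E(\varphi_0)\le C$.

Now $F$ is $e^{-\kappa\varphi_0-\hat h}$ divided by its integral, and that integral is bounded below. So \eqref{MT} bounds $F$ in $L^s$, and Ko\l odziej's estimate \cite{Ko} bounds $\varphi_0$. Integrating \eqref{KE} bounds $\varphi$, and hence bounds $F$ from below. Since $\Ric(\omega_\varphi)\ge0$, the Chern--Lu inequality and the maximum principle for $\log\tr_{\omega_\varphi}\omega_{FS}-C\varphi$ give $\omega_\varphi\ge C^{-1}\omega_{FS}$. The upper bound follows from the determinant.
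\end{proof}

The metrics $\omega_\varphi$ have fixed volume and Ricci curvature at least $\kappa$, so they satisfy a uniform Sobolev inequality. In particular, $L^2$-normalized eigenfunctions with bounded eigenvalue are uniformly bounded, together with their gradients \cite{Li}. The next proof uses almost holomorphic vector fields, as in \cite{Be}.

\begin{lemma}\label{gap}
There is $\eta_1>0$ such that, for every smooth $h\in\cS$ and every smooth solution of \eqref{KE}, the non-zero eigenvalues of $-\Delta_{\omega_\varphi}$ are at least $\kappa+\eta_1$.
\end{lemma}

\begin{proof}
Let $f$ be a real eigenfunction with eigenvalue $\lambda>0$ and $\int f^2Fd\sigma=1$. Let $X=g^{i\bar j}f_{\bar j}\partial_i$, where $g$ is the metric $\omega_\varphi$. The Bochner formula reads
\begin{equation}\label{boch}
\int\big(|\bar\partial X|^2_{g}+\rho_h(X,\bar X)\big)Fd\sigma=\lambda(\lambda-\kappa).
\end{equation}
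So $\lambda\ge\kappa$. If the lemma fails, there are $h_l,\varphi_l,F_l,f_l,X_l$ with $\lambda_l\to\kappa$.

\emph{Step 1: a limit vector field.} Pass to a subsequence along which $\hat h_l\to\hat h$, with $h\in\cS$, and $\varphi_l\to\varphi$. As the functions are quasi-psh, the convergence holds in $W^{1,1}$ and almost everywhere. By Lemma \ref{base}, $F_l\to F$ in $L^1$ and $\omega_{\varphi_l}\to\omega_\varphi$ weakly in $L^s$.

The same lemma gives $|X_l|_{FS}\le C$ and $|\bar\partial X_l|_{FS}^2\le CF_l|\bar\partial X_l|_{g_l}^2$. By \eqref{boch} and elliptic estimates, a subsequence of the $X_l$ converges in $W^{1,2}$, and boundedly almost everywhere, to a holomorphic vector field $X$. Also $|f_l|\le C$ and $|df_l|^2_{FS}\le CF_l$. So we may assume that $f_l\to f$ almost everywhere. Then $\int fFd\sigma=0$ and $\int f^2Fd\sigma=1$, so $f$ is not constant.

\emph{Step 2: it preserves $e^{-h}dV$.} Lift $X$ to a linear vector field on $\C^k$ and put $\Phi=\log|x|^2+\varphi$. In the limit, the definition of $X_l$ gives $\bar\partial f=\bar\partial(X\Phi)$. After adding a multiple of the Euler field to the lift, we have $f=X\Phi$. Since $f$ is not constant, $X$ is not a multiple of the Euler field.

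The eigenvalue equation is $\operatorname{div}_{FS}X_l+X_l(\log F_l)=-\lambda_lf_l$. Its limit is
\[
\operatorname{div}_{FS}X-\kappa X\varphi-X\hat h=-\kappa f .
\]
Since $\operatorname{div}_{FS}X=\tr X-kX(\log|x|^2)$ and $\kappa+\gamma=k$, this says that $Xh=\tr X$. Hence the linear maps $T_t=\exp(tX)$, $t\in\C$, preserve the measure $e^{-h}dV$ on $\C^k$.

\emph{Step 3: contradiction.} Let $\chi_t=\log(|T_tx|^2/|x|^2)$, so that $E(\chi_t)=k^{-1}\log|\det T_t|^2$. The measure $\nu_t=e^{-\kappa\chi_t-\hat h}\sigma$ is a fixed multiple of the push-forward to $\PP^{k-1}$ of the restriction of $e^{-h}dV$ to $\{|T_tx|<1\}$. Therefore $\nu_t=(T_{-t})_*\nu_0$. By \eqref{MT},
\[
\|d\nu_t/d\sigma\|_{L^s}\le\Lambda^{1/s}|\det T_t|^{-2\kappa/k}.
\]
The mass of $\nu_t$ does not depend on $t\in\C$, so $\tr X=0$ and these densities are bounded in $L^s$. But $T_t$ is unbounded in $SL(k,\C)$. Along some sequence, $T_{-t}/\|T_{-t}\|$ converges to a non-zero singular matrix. Then $\nu_t$ converges to a non-zero measure supported on a proper linear subspace, which contradicts the $L^s$ bound.
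\end{proof}

\begin{proposition}\label{cont}
For smooth $h\in\cS$, equation \eqref{KE} has a unique smooth solution $\varphi_h$. The map $h\mapsto\varphi_h$ extends continuously from $\cS$ to $C^0(\PP^{k-1})$.
\end{proposition}

\begin{proof}
Consider the segment joining two smooth elements of $\cS$. The linearized operator $\Delta_{\omega_\varphi}+\kappa$ is invertible by Lemma \ref{gap}. The set of solutions over the segment is compact by Lemma \ref{base} and Evans--Krylov theory. So every solution continues uniquely along the segment. The solutions for $h_0$ are isolated and are permuted by the connected group $U(k)$. They are therefore constant, and there is exactly one. This proves the first claim.

Along the segment from $h$ to $h'$ we have $(\Delta_{\omega_\varphi}+\kappa)\dot\varphi=\hat h-\hat h'$. Lemma \ref{gap} bounds $\dot\varphi$ in $L^2(F\sigma)$ by the right hand side. Moser iteration with the uniform Sobolev inequality, followed by H\"older's inequality and the $L^s$ bound on $F$, gives $\|\dot\varphi\|_\infty\le C\|\hat h-\hat h'\|_{L^r(\sigma)}$ for a fixed large $r$. Integrate along the segment and use the density of smooth elements.
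\end{proof}

\subsection{The cones}
For $h\in\cS$ and $\lambda>0$ define
\[
U_h(x)=|x|^{2c}e^{c\varphi_h},\qquad V_h(x,y)=U_h(x)+|y|^2,\qquad D_\lambda(x,y)=(\lambda^{1/c}x,\lambda y),\qquad\Omega_\lambda=D_\lambda\B .
\]
The functions $\log U_h$ and $\log V_h$ are psh. For smooth $h$, the form $dd^cU_h$ is a K\"ahler cone metric on $\C^k\setminus0$ with radius $U_h^{1/2}$ and transverse metric $c\,\omega_{\varphi_h}$. Its determinant is $c^{k+1}|x|^{-2\gamma}e^{\kappa\varphi_h}F=e^{-h}$. Writing $\mu_h=e^{-h}dV$, we obtain
\begin{equation}\label{cone}
\MA(V_h)=e^{-h},\qquad V_h\circ D_\lambda=\lambda^2V_h,\qquad \mu_h\{V_h<r^2\}=c^k\,|\B|\,r^{2n}.
\end{equation}
The first identity holds across $\{x=0\}$ because $V_h$ is locally bounded. The last follows by integrating along the complex lines of $\C^k$. By Proposition \ref{cont} and (DK), these identities hold for all $h\in\cS$.

The $V_h$ form a compact family of continuous functions, positive away from $0$. We fix $a_0>0$ and $a\in(0,1/2)$ such that, for all $h\in\cS$,
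\begin{equation}\label{a0}
V_h\ge a_0\ \text{ on }\partial\B,\qquad V_h\le a_0/4\ \text{ on }\Omega_a .
\end{equation}

\section{Rescalings at infinity}\label{resc}

Let $\cL$ be the set of psh functions on $\C^n$ which have mean zero on $\B$ and are at most $\gamma\log(1+|z|^2)+O(1)$. It is compact in every $L^r_{loc}$, $r<\infty$. It contains $\cS$, and it contains $\psi_A$ for every invertible linear map $A$.

\subsection{Tangent potentials}
Say that $\psi$ has \emph{full growth} on $\Pi$ if $\sup_{\Pi\cap R\B}\psi/\log R^2\to\gamma$ as $R\to\infty$.

\begin{lemma}\label{tangent}
The function $\psi$ has full growth on almost every $k$-plane. If it has full growth on $\Pi$, then all tangent potentials along $\Pi$ are homogeneous.
\end{lemma}

\begin{proof}
On almost every line through $0$, the circle mean of $\psi$ is a finite convex function of $\log R^2$ with limiting slope at most $\gamma$. The average over all lines is the spherical mean, whose limiting slope is $\gamma$. By monotone convergence the slope is $\gamma$ on almost every line. This gives the first claim.

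For admissible $A$, consider the convex function
\[
N(t_1,t_2)=\sup\{\psi(Rx,By):|x|\le e^{t_1},\ |y|\le e^{t_2}\}-2\gamma(t_1+\log R)
\]
on the square $|t_1|,|t_2|\le\frac{1-b}{2}\log R$. There $|By|\le e^{t_1}R$, so the growth bound on $\psi$ gives $N\le C$. Taking $y=0$ and using full growth gives $N\ge-o(\log R)$. By convexity, the Lipschitz constant of $N$ on the concentric square of half the size tends to zero as $R\to\infty$.

By Hartogs' lemma, a tangent potential $h$ therefore satisfies
\[
\sup\{h:|x|\le e^{t_1},\ |y|\le e^{t_2}\}=2\gamma t_1+\text{const}\qquad\text{for all }t_1,t_2.
\]
So $h$ is bounded above in $y$, hence independent of $y$, and $h\le\gamma\log|x|^2+C$. For $x\ne0$, the function $\zeta\mapsto h(\zeta x)-\gamma\log|\zeta|^2$ is subharmonic and bounded above on $\C^*$, so it is constant.
\end{proof}

\begin{proposition}\label{criterion}
Suppose that $\psi$ has full growth on $\Pi$, and that $e^{-(k/\gamma)\hat h}\in L^1(\sigma)$ for every tangent potential $h$. Then $\rho$ is stable along $\Pi$. The integrability holds if $k=1$, or if all Lelong numbers of $\hat h$ are less than $\gamma/k$ (normalized so that $\log|x_1|^2$ has Lelong number one).
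\end{proposition}

\begin{proof}
The last sentence is trivial for $k=1$, and is Skoda's integrability theorem otherwise. The tangent potentials form a compact set. By openness \cite{Be2} and (DK), there is $p_0>k/\gamma$ such that $\int e^{-p_0\hat h}d\sigma$ is bounded on this set. Since $\omega_{FS}$ minimizes the untwisted Ding functional, $\int e^{-k(\varphi-E(\varphi))}d\sigma\le1$. H\"older's inequality now gives \eqref{MT} with $1/s=\kappa/k+1/p_0<1$.
\end{proof}

\subsection{Rescaling the equation}
Write $\|\cdot\|$ for the norm of $L^2(2\B)$. For $\psi\in\cL$ let $h_\psi$ be the nearest point of the compact convex set $\cS$, and put $d(\psi)=\|\psi-h_\psi\|$. The map $\psi\mapsto h_\psi$ is $1$-Lipschitz. By compactness and (DK),
\begin{equation}\label{Lp}
\|e^{-\psi}-e^{-h}\|_{L^p(\B)}\to0\quad\text{as }\|\psi-h\|\to0,\quad\text{uniformly in }\psi\in\cL,\ h\in\cS.
\end{equation}
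Fix $\delta_1>0$ such that $\|e^{-\psi}\|_{L^p(\B)}\le C$ whenever $d(\psi)\le\delta_1$. Note also that $e^{-\psi}\ge C^{-1}$ on $\B$ for all $\psi\in\cL$.

If $u$ solves \eqref{MA} on $A\B$, put
\[
u_A=t_A\,u\circ A,\qquad\text{where}\quad t_A^n|\det A|^2=\exp\av_\B(\psi\circ A).
\]
Then $\MA(u_A)=e^{-\psi_A}$, and $(u_A)_{A'}=u_{AA'}$. Let $\cP$ be the space of real parts of holomorphic polynomials of degree at most two. We measure the distance to a cone by
\[
e(u,\psi)=\min_{q\in\cP}\ \sup_\B|u-q-V_{h_\psi}|.
\]

\subsection{Smooth approximations}\label{approx}
Let $\psi$ be as in Theorem \ref{thm2}. Stability says that $d(\psi_A)\to0$ as $R\to\infty$, uniformly over admissible $A$. By \eqref{Lp}, $e^{-\psi}\in L^p_{loc}(\C^n)$.

Let $\psi^i\downarrow\psi$ be the convolutions of $\psi$ with a radial mollifier of radius $1/i$. They are smooth and psh, have the same growth as $\psi$, and converge smoothly wherever $\psi$ is smooth. We need two more properties.
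\begin{enumerate}
\item[(i)] For each $i$, the function $e^{-\psi^i/n}$ and its derivatives of order at most two grow at most polynomially.
\item[(ii)] $\sup_i d(\psi^i_A)\to0$ as $R\to\infty$, uniformly over admissible $A$.
\end{enumerate}
For (i), note that the means of $\psi$ over balls centred at $z$ are convex in the logarithm of the radius, with slope at most $2\gamma$. Comparing with a ball of radius $2|z|+2$ gives $\int_{z+\B}|\psi|\,dV=O(\log(2+|z|))$. So $\psi^i$ and its derivatives are $O(\log(2+|z|))$.

For (ii), we have $0\le\psi^i-\psi\le\psi^1-\psi$. The function $\psi^1\circ A$ is an average of translates of $\psi\circ A$ by vectors with $|x|\le1/R$ and $|y|\le1$. Tangent potentials do not depend on $y$, so $\|(\psi^1-\psi)\circ A\|\to0$.

\section{Linear analysis}\label{lin}

In this section $h\in\cS$ is smooth, and we write $U=U_h$, $V=V_h$, $\omega=dd^cV$ and $\mu=\mu_h$. In the coordinates $(U^{1/2}x/|x|,y)$ the metric is bi-Lipschitz to the Euclidean one, the sets $\{V<r^2\}$ are round balls, and $D_\lambda$ is scalar multiplication. So the classical theory of uniformly elliptic operators in divergence form applies. We use it only qualitatively, since the bi-Lipschitz constant depends on $h$.

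Harmonic functions are weak solutions in $W^{1,2}_{loc}$. They are continuous, and smooth off the polar set $\{x=0\}$. On a ball $\{V<r^2\}$ they expand into homogeneous harmonic functions, and those of different degrees are orthogonal on each sphere $\{V=\text{const}\}$. Degrees refer to $D_\lambda$.

\subsection{Harmonic functions of low degree}
For a Hermitian matrix $Q$ of size $n-k$ put
\[
w_Q=y^*Qy-k^{-1}(\tr Q)\,U(x).
\]
This function is harmonic of degree two. The following is a uniform, twisted version of a result of Hein--Sun \cite{HS}.

\begin{lemma}\label{harm}
There is $\eta\in(0,1)$, independent of $h$, such that every homogeneous harmonic function of degree at most $2+\eta$ has the form $q+w_Q$ with $q\in\cP$.
\end{lemma}

\begin{proof}
First let $f=f(x)$ be harmonic of degree $d\le2+\eta$. We claim that $f\in\cP$. If $d=0$ then $f$ is constant, so let $d>0$. Decompose $f$ into Fourier modes under $x\mapsto e^{it}x$. Let $Z=c^{-1}\sum x_i\partial_{x_i}$, so that $ZU=U$. A mode satisfies
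\[
Zf=\alpha f,\qquad\bar Zf=\beta f,\qquad\alpha+\beta=d,\qquad \ell:=c(\alpha-\beta)\in\mathbb Z .
\]
After conjugating we may take $\ell\ge0$. Then $\xi=U^{-\beta}f$ is a smooth section of $\mathcal O(\ell)$ over $\PP^{k-1}$. We give this bundle the metric $U^{\beta-\alpha}$, whose curvature is $(\alpha-\beta)\omega_T$ with $\omega_T=c\,\omega_{\varphi_h}$.

Take local coordinates $(\zeta,v)$ with $Z=\partial_\zeta$ and $\log U=\zeta+\bar\zeta+|v|^2+O(|v|^4)$. Then $f=e^{\alpha\zeta+\beta\bar\zeta+\beta|v|^2+O(|v|^4)}\xi(v)$, and at $v=0$ we have $U\Delta f=f_{\zeta\bar\zeta}+\sum f_{v_i\bar v_i}$. So $\Delta f=0$ becomes
\[
\bar\partial^*\bar\partial\,\xi=\beta(\alpha+k-1)\,\xi\qquad\text{on }(\PP^{k-1},\omega_T).
\]
If the eigenvalue is zero then $\beta=0$, and $f$ is a holomorphic polynomial of degree $cd<3$. Suppose that it is not zero, so that $k\geq2$. Since $\Ric(\omega_T)\ge k\omega_T$, the Bochner--Kodaira inequality gives $\beta(\alpha+k-1)\ge k+\alpha-\beta$, that is, $\beta\ge1$. If $\ell\ge1$, then $d=2\beta+\ell/c>3$. If $\ell=0$, Lemma \ref{gap} gives $\frac d2(\frac d2+k-1)\ge k+\eta_1/c$. Both cases are excluded for small $\eta$. This proves the claim.

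Now take also $\eta<1/c-1$, and let $f(x,y)$ be harmonic of degree at most $2+\eta$. By difference quotients its $y$-derivatives are harmonic, and so continuous. Those of order three have negative degree, so they vanish. Thus $f$ is a real polynomial of degree at most two in $y$.

The coefficients of its quadratic and linear terms are harmonic functions of $x$ of degree at most $1+\eta<1/c$. By the claim they are constant. Let $Q$ be the Hermitian part of the quadratic term. Then $f-w_Q$ is an element of $\cP$ plus a harmonic function of $x$, and the claim applies again.
\end{proof}

\subsection{Linearization of the Monge--Amp\`ere equation}
We use the comparison principle, integration by parts and the Chern--Levine--Nirenberg (CLN) inequality for continuous psh functions \cite{GZ}. We also use the following inequality \cite{Di}.
\begin{itemize}
\item[(M)] If $\MA(u)\geq F$ and $\MA(v)\ge F$, then all mixed Monge--Amp\`ere measures of $u$ and $v$ are at least $F\,dV$. In particular $\MA((1-t)u+tv)\ge F$ for $0\le t\le1$.
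\end{itemize}

\begin{proposition}\label{linear}
Let $u$ be continuous and psh on $\B$, with $\MA(u)=e^{-h}$ and $|u-V|\le\eps\le1$. Then there are $q\in\cP$ and a Hermitian matrix $Q$, with $\sup_\B|q|+|Q|\le C\eps$, such that
\[
\av_{\Omega_r}|u-V-q-w_Q|\le C\eps r^{2+\eta}+C\eps^2r^{-2n}\qquad(0<r\le1).
\]
The mean is taken with respect to $dV$, and $C$ does not depend on $h$.
\end{proposition}

\begin{proof}
Put $w=u-V$ and $\omega_u=dd^cu$. By (M), $dd^cw\wedge\omega^{n-1}\ge0$. We show that this measure has mass $O(\eps^2)$ on $\mathcal B=\{V<a_0/4\}$. Set
\[
T=\sum_{i=0}^{n-1}\omega_u^i\wedge\omega^{n-1-i},\qquad S=\sum_{i=0}^{n-2}(n-1-i)\,\omega_u^i\wedge\omega^{n-2-i}.
\]
The equation $\omega_u^n=\omega^n$ can be written in either of the forms
\[
dd^cw\wedge T=0,\qquad n\,dd^cw\wedge\omega^{n-1}=-(dd^cw)^2\wedge S .
\]
The first gives $2\,i\partial w\wedge\bar\partial w\wedge T=dd^c(w^2)\wedge T$. By \eqref{a0}, $\{V\le a_0/2\}$ lies in a fixed compact subset of $\B$. Integrating against a cutoff and using CLN, we get
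\[
\int_{\{V\le a_0/2\}}i\partial w\wedge\bar\partial w\wedge T\le C\eps^2 .
\]
Let $\chi=\chi(V)\geq 0$ be a cutoff which is $1$ on $\mathcal B$ and is supported in $\{V<a_0/2\}$. Since $\log V$ is psh, $i\partial V\wedge\bar\partial V\le V\omega$, so $-C\omega\le dd^c\chi\le C\omega$. The second form of the equation and the inequality $\omega\wedge S\le nT$ give
\begin{equation}\label{mass}
n\int\chi\,dd^cw\wedge\omega^{n-1}=\int i\partial w\wedge\bar\partial w\wedge dd^c\chi\wedge S\le C\eps^2 .
\end{equation}

The function $w$ is continuous, and subharmonic off a polar set. So it is subharmonic, and its Riesz measure does not charge that set. Let $f$ be the harmonic function on $\mathcal B$ with the boundary values of $w$. Then $|f|\le\eps$ and $f\ge w$. Since $\Delta_\omega V=n$, Green's formula and \eqref{mass} give
\[
n\int_{\mathcal B}(f-w)\,d\mu=\int_{\mathcal B}(a_0/4-V)\,\Delta_\omega w\,d\mu\le C\eps^2 .
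\]

By Lemma \ref{harm}, the part of $f$ of degree at most $2+\eta$ is $q+w_Q$. By orthogonality its $L^2(\mu)$ mean on $\mathcal B$ is at most $\eps$. The $L^2(\mu)$ mean of the remainder on $\{V<r^2\}\subset\mathcal B$ is at most $C\eps r^{2+\eta}$.

We have $\Omega_r\subset\{V<Cr^2\}$. Also $e^{-h}\ge C^{-1}$ on $\B$, so by scaling the Lebesgue mean of a non-negative function on $\Omega_r$ is at most $Cr^{-2n}$ times its $\mu$-integral. This gives the inequality for $r\le C^{-1}$.

It also shows that $q+w_Q$ is $O(\eps)$ in $L^1(\Omega_a,dV)$. Its complex Hessian in $y$ is the constant matrix $Q$, so $|Q|\le C\eps$. Then $|q|\le C\eps$, because $\cP$ is finite dimensional. For $r\geq C^{-1}$ the inequality is now immediate.
\end{proof}

\section{A priori estimates for the Monge--Amp\`ere equation}\label{est}

We use Ko\l odziej's theorem \cite{Ko} in the following form.
\begin{itemize}
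\item[(K)] Let $p'>1$ and $0\le F\in L^{p'}(\B)$. The problem $\MA(u)=F$ with continuous boundary values has a unique psh solution in $C^0(\overline\B)$. Two such solutions satisfy
\[
\sup_\B|u_1-u_2|\le\sup_{\partial\B}|u_1-u_2|+C_{p'}\|F_1-F_2\|_{L^{p'}}^{1/n}.
\]
\end{itemize}

\subsection{A mean value inequality}
The next lemma plays the role of the non-concentration estimate of \cite{CS}. Its proof uses an auxiliary Monge--Amp\`ere equation, in the spirit of \cite{CC}, and needs no regularity of the cone.

\begin{lemma}\label{mvi}
For every $\nu\in(0,1)$ there are $\eps_1,C_\nu>0$ with the following property. Let $h\in\cS$, and let $\psi\in\cL$ satisfy $d(\psi)\le\delta_1$. Let $u\in C^0(\overline\B)$ be psh, with $\MA(u)=e^{-\psi}$ and $|u-V_h|\le\eps_1$. Then
\begin{equation}\label{mv}
\sup_{\Omega_a}f\le\nu\sup_\B f_++C_\nu\int_\B f_+\,dV
\end{equation}
in each of the following cases:
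\begin{enumerate}
\item[(a)] $f=v-u\le\eps_1$, where $v\in C^0(\overline\B)$ is psh and $\MA(v)\ge e^{-\psi}$;
\item[(b)] $u$ is smooth and strictly psh on $\overline\B$, $f$ is smooth on $\overline\B$, and $\Delta_{dd^cu}f\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $M=\sup f_+$, which we may assume is positive, and let $O=\{f>\nu M/3\}\cap\B$. Solve $\MA(w)=1_Oe^{-\psi}$ with zero boundary values. By (K) with some $p'\in(1,p)$ and H\"older's inequality, $-C|O|^\alpha\le w\le0$ for a fixed $\alpha>0$.

Write $V=V_h$. Define $W=V$ where $V\le a_0/4$, and $W=\frac{a_0}4(1+\log(4V/a_0))$ elsewhere. This is a convex increasing function of $\log V$, so it is psh. We have $W\le V$. By \eqref{a0}, $W=V$ on $\Omega_a$ and $V-W\ge0.4\,a_0$ on $\partial\B$.

Take $\eps_1\le a_0/10$, and put
\[
t=4M/a_0<1,\qquad \tilde v=(1-t)v+t(W+w).
\]
By (M), $\MA(\tilde v)\ge\MA(u)$ on $O$. Moreover
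\[
\tilde v-u=(1-t)f+t(W-u)+tw .
\]
This is at most $M-0.3\,a_0t<0$ on $\partial\B$, and at most $\nu M/3+t\eps_1$ on $\partial O\cap\B$. By the comparison principle it is at most $\nu M/3+t\eps_1$ on $O$. On $O\cap\Omega_a$ we get
\[
f\le\nu M/3+tM+2t\eps_1+t|w|\le M\big(\nu/3+C\eps_1+C|O|^\alpha\big).
\]
Choose $\eps_1$ with $C\eps_1\le\nu/3$. If $C|O|^\alpha\le\nu/3$, then $f\le\nu M$ on $\Omega_a$. Otherwise $|O|$ is bounded below in terms of $\nu$, and $\int f_+\ge\nu M|O|/3$ gives $M\le C_\nu\int f_+$.

(b) Fix $t'>0$. For small $t>0$, the function $v=u+t(f+t'|z|^2)$ satisfies the assumptions of (a). Divide the resulting inequality by $t$ and let $t'\to0$.
\end{proof}

\subsection{Passing to a smaller scale}
For a positive Hermitian matrix $H$ of size $n-k$, define
\[
\tau=(\det H)^{-1/k},\qquad G=\tau^{1/2}H^{-1/2},\qquad M_H=\tau U_h+y^*Hy .
\]
Then $\MA(M_H)=e^{-h}$, $M_H(x,Gy)=\tau V_h(x,y)$ and $(\det G)^2=\tau^n$.

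Fix a test function $\chi_0\ge0$ on $\B$ with integral one. Given $\theta\in(0,1)$ and a continuous function $u$ on $\B$, set
\[
H(u)_{ij}=\int\chi_0\,\partial_{\bar y_i}\partial_{y_j}\big(\theta^{-2}u\circ D_\theta\big)\,dV .
\]
This depends linearly and continuously on $u$. It vanishes on $\cP$, and $H(M_H)=H$. When $H(u)>0$, let $G(u)$ be the corresponding matrix $G$, and put
\[
A'(u)(x,y)=D_\theta(x,G(u)y).
\]
If $k=n$ there are no matrices: we take $\tau=1$ and $A'=D_\theta$. Matrix norms $|\cdot|$ are Hilbert--Schmidt norms.

\begin{proposition}\label{step}
There are $\theta,\eps_0,C_0>0$, and for each $\eps\le\eps_0$ a number $\delta(\eps)\in(0,\delta_1]$, with the following property. Let $\psi\in\cL$ satisfy $d(\psi)\le\delta(\eps)$. Let $u\in C^0(\overline\B)$ be psh, with $\MA(u)=e^{-\psi}$ and $e(u,\psi)\le\eps$. Then $H(u)>0$, and $A'=A'(u)$ satisfies
\[
|\log G(u)^2|\le C_0\eps,\qquad A'(2\B)\subset\Omega_a,\qquad4\le t_{A'}\le C,\qquad e(u_{A'},\psi_{A'})\le\eps/2 .
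\]
\end{proposition}

\begin{proof}
In this proof $C$ is independent of $\theta$ and $\eps$. We write $o(1)$ for quantities which tend to zero with $\delta$, uniformly, when $\theta$ and $\eps$ are fixed.

After subtracting an element of $\cP$, we have $|u-V_{h_\psi}|\le\eps$. Choose a smooth $h\in\cS$ with $\|h-h_\psi\|\le\delta$. Let $u'$ solve $\MA(u')=e^{-h}$ with the boundary values of $u$. By \eqref{Lp}, (K) and Proposition \ref{cont}, $u'-u=o(1)$ and $|u'-V_h|\le2\eps$.

Apply Proposition \ref{linear} to $u'$, and put $H_0=I+Q$. Since $M_{H_0}=V_h+w_Q+O(\eps^2)U_h$, the function $f=u'-q-M_{H_0}$ satisfies
\[
\av_{\Omega_r}|f|\le C\eps r^{2+\eta}+C\eps^2r^{-2n}.
\]
The functions $r^{-2}(u'-q)\circ D_r$ and $M_{H_0}$ both solve $\MA=e^{-h}$, and both are within $C\eps r^{-2}$ of $V_h$ on $\B$. Suppose that $\eps\le C^{-1}\theta^2$ and $r\ge\theta$. Then Lemma \ref{mvi}(a) applies to this pair, in both orders, with $\nu=a^3$. It gives
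\[
\sup_{\Omega_{ar}}|f|\le a^3\sup_{\Omega_r}|f|+C\eps r^{2+\eta}+C\eps^2r^{-2n}.
\]
Iterate from $r=1$, using $\eta<1$ and $2\B\subset\Omega_2$. For small $\delta$ we obtain
\begin{equation}\label{close}
\big|\theta^{-2}(u-q)\circ D_\theta-M_{H_0}\big|\le C\eps'\quad\text{on }2\B,\qquad\eps'=\eps\theta^\eta+\eps^2\theta^{-2n-2}.
\end{equation}
We will choose the constants so that $\eps'\le\eps$. Then $H(u)=H_0+O(\eps')=I+O(\eps)$, which proves the bound on $G(u)$. It also shows that \eqref{close} holds with $H(u)$ in place of $H_0$. If $\theta\le a/4$, then $A'(2\B)\subset\Omega_{4\theta}\subset\Omega_a$.

By homogeneity $h_{A'}=h$, and the factor $t_{A'}$ computed for $h$ is $\theta^{-2}\tau^{-1}$. Hence, for $\psi$,
\[
\|\psi_{A'}-h\|=o(1),\qquad t_{A'}=(1+o(1))\,\theta^{-2}\tau^{-1},\qquad V_{h_{\psi_{A'}}}=V_h+o(1).
\]
Compose \eqref{close} with $(x,y)\mapsto(x,G(u)y)$ and divide by $\tau$. This gives $e(u_{A'},\psi_{A'})\le C\eps'+o(1)$. Now fix $\theta\leq a/4$ with $C\theta^\eta\le1/8$. Then choose $\eps_0$ with $C\eps_0\theta^{-2n-2}\le1/8$, and finally choose $\delta(\eps)$.
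\end{proof}

From now on $\theta$ is fixed, and constants may depend on it. We are free to decrease $\eps_0$.

\subsection{$C^0$ estimate}
Let $\psi$ be as in Theorem \ref{thm2}, with the approximations $\psi^i$ of Subsection \ref{approx}. We consider maps
\[
A_j(x,y)=(\theta^{-j/c}x,\ \theta^{-j}N_jy),\qquad X_j=\log(N_jN_j^*).
\]
There is $\zeta>0$ such that $A_j$ is admissible whenever $|X_j|\le\zeta j$. We decrease $\eps_0$ so that $C_0\eps_0\le\zeta/2$, and so that $\eps_0$ is at most the constant $\eps_1$ of Lemma \ref{mvi} for $\nu=1/2$.

Fix a mollifier so narrow that the mollification $\tilde V_h$ is within $\eps_0/2$ of $V_h$ on $\overline\B$ for all $h\in\cS$. By property (ii) in Subsection \ref{approx}, together with \eqref{Lp} and (K), there is $j_0\geq1$ such that the following hold for all $i$ and all admissible $A$ with $R\ge\theta^{-j_0/c}$.
\begin{itemize}
\item $d(\psi^i_A)\le\delta(\eps_0)$.
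\item The solution $v$ of
\begin{equation}\label{dir}
\MA(v)=e^{-\psi^i_A}\ \text{ on }\B,\qquad v=\tilde V_{h}\ \text{ on }\partial\B,\qquad h=h_{\psi^i_A},
\end{equation}
satisfies $e(v,\psi^i_A)\le\eps_0$.
\end{itemize}
This solution is smooth and strictly psh on $\overline\B$ by \cite{CKNS}. By (K) it depends continuously on $A$ in the uniform norm.

\begin{proposition}\label{C0}
For every $i$ and every $K>j_0$, there are maps $A_j$, $j_0\le j\le K$, with $|X_j|\le\zeta j/2$, and a smooth solution $u$ of $\MA(u)=e^{-\psi^i}$ on $A_K\overline\B$, such that $u_{A_K}$ solves \eqref{dir} and
\[
e(u_{A_j},\psi^i_{A_j})\le\eps_0\quad(j_0\le j\le K),\qquad A_{j-1}=A_j\,A'(u_{A_j})\quad(j_0<j\le K).
\]
\end{proposition}

\begin{proof}
Given a Hermitian matrix $X$ with $|X|<\zeta K$, put $N_K=\exp(X/2)$ and define $u$ by \eqref{dir}. As long as $j>j_0$ and $|X_j|<\zeta j$, Proposition \ref{step} applies at level $j$. It defines $N_{j-1}=N_jG_j$, with $G_j=G(u_{A_j})$, and it preserves the bound on $e$. If $k=n$ the proof is complete. Otherwise we must choose $X$ so that the process does not stop.

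Each $X_j$ depends continuously on $X$ on the open set where it is defined. The logarithm does not increase the invariant distance between positive matrices \cite[Theorem 6.1.4]{Bh}. Therefore
\[
|X_{j-1}-X_j|=\big|\log(N_jG_j^2N_j^*)-\log(N_jN_j^*)\big|\le|\log G_j^2|\le\zeta/2 .
\]
Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Put
\[
\chi_j=\prod_{l=j}^K\chi\Big(\frac{|X_l|}{\zeta l}\Big),\qquad Y_j=X+\sum_{l=j+1}^K\chi_l\,(X_{l-1}-X_l).
\]
A term is taken to be zero once one of its cutoffs vanishes. Then the $Y_j$ are continuous functions on the space of all Hermitian matrices, and $Y_{j_0}-X$ is bounded. By Brouwer's theorem there is $X$ with $Y_{j_0}=0$.

For this $X$ we have $|Y_j|\le\zeta(j-j_0)/2$ for all $j$. Since $X_K=Y_K$, it follows that $\chi_K=1$, and so $X_{K-1}=Y_{K-1}$. By descending induction, $\chi_j=1$ and $X_j=Y_j$ for all $j$.
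\end{proof}

\subsection{$C^2$ estimate}
Let $\omega_{euc}=dd^c|z|^2$. With $u$ as in Proposition \ref{C0}, put $\omega_j=dd^cu_{A_j}$ and $f_j=\log\tr_{\omega_j}\omega_{euc}$.

\begin{proposition}\label{C2}
For $j_0\le j<K$ we have $\sup_\B f_j\le C+C_i\,K\,2^{j-K}$. Here $C$ is independent of $i$, $j$ and $K$, and $C_i$ is independent of $j$ and $K$.
\end{proposition}

\begin{proof}
The interior estimate of Bedford--Taylor for the ball \cite[Theorem 6.7]{BT} bounds the second derivatives of the solution of \eqref{dir} on $\frac12\B$. The bound is a constant times the sum of the $C^2$ norms of the boundary data and of $e^{-\psi^i_A/n}$. For $A=A_K$ this is at most $e^{C_iK}$, by property (i) in Subsection \ref{approx}. Since the determinant is bounded below and $A'\B\subset\frac12\B$, we get $f_{K-1}\le C_iK$ on $\B$.

Now let $j_0<j<K$. Since $\Ric(\omega_j)\ge0$ and $\omega_{euc}$ is flat, the Chern--Lu inequality gives $\Delta_{\omega_j}f_j\ge0$. The bound on $e$ at level $j+1$ shows that $u_{A_j}$ is bounded by $C$ on $2\B$, modulo $\cP$. By CLN and the lower bound on the determinant,
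\[
\int_\B(f_j)_+\,dV\le C\int_\B\omega_{euc}\wedge\omega_j^{n-1}\le C .
\]
Finally $f_{j-1}\le f_j\circ A'+C$ and $A'\B\subset\Omega_a$. So Lemma \ref{mvi}(b) gives
\[
\sup_\B(f_{j-1})_+\le\tfrac12\sup_\B(f_j)_++C ,
\]
and the result follows by iteration.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}: existence and completeness}
Choose $K_i>2i+j_0$ with $C_iK_i2^{i-K_i}\le1$. Let $u^i$ and $A_j^i$ be given by Proposition \ref{C0} with $K=K_i$. After passing to a subsequence, $A^i_j\to A_j$ for every $j\ge j_0$. Write $t_j=t_{A_j}$. Proposition \ref{step} gives
\begin{equation}\label{nest}
A_{j-1}(2\B)\subset A_j\B,\qquad4\le t_{j-1}/t_j\le C .
\end{equation}
In particular the ellipsoids $A_j\B$ exhaust $\C^n$.

Subtract an element of $\cP$ from $u^i$ so that it is bounded on $A^i_{j_0}\B$, independently of $i$. On each $A^i_j\B$, it differs from an element of $\cP$ by a function bounded independently of $i$. That element is then bounded on $A^i_{j_0}\B$, and hence bounded in $\cP$. So the $u^i$ are locally uniformly bounded. A subsequence converges in every $L^r_{loc}$, $r<\infty$, to a locally bounded psh function $u$. By Proposition \ref{C2},
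\begin{equation}\label{lower}
dd^cu_{A_j}\ge C^{-1}\omega_{euc}\quad\text{on }\B,\qquad j\ge j_0.
\end{equation}

On a fixed compact set, the eigenvalues of $dd^cu^i$ are bounded below and their product is $e^{-\psi^i}\le e^{-\psi}$. So the coefficients of all the forms $(dd^cu^i)^l$, $l\le n$, are bounded in $L^p$. We have $(dd^cu^i)^{l+1}=dd^c\big(u^i(dd^cu^i)^l\big)$, and $u^i\to u$ in the dual Lebesgue space. By induction on $l$, $(dd^cu^i)^l\to(dd^cu)^l$ weakly in $L^p_{loc}$. Hence $\MA(u)=e^{-\psi}$.

Where $\psi$ is smooth, the forms $dd^cu^i$ are locally uniformly equivalent to $\omega_{euc}$. The interior $C^{2,\alpha}$ estimate \cite{Wa} and Schauder theory show that $u$ is smooth there.

By \eqref{lower}, $dd^cu$ dominates $C^{-1}t_j^{-1}(A_j)_*\omega_{euc}$ on $A_j\B$. Consecutive forms of this kind are uniformly equivalent, so a partition of unity patches them into a Hermitian metric below $dd^cu$. By \eqref{nest}, a path crossing $A_j\B\setminus A_{j-1}\B$ has length at least $C^{-1}t_j^{-1/2}$ in this metric. These lengths tend to infinity, so the metric is complete.

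It remains to check the asymptotics. Suppose that $e(u^i_{A^i_j},\psi^i_{A^i_j})\le2^{-l}\eps_0$ for $j_l\le j\le K_i-l$. Choose $j_{l+1}\ge j_l$, independent of $i$, beyond which $d(\psi^i_{A^i_j})\le\delta(2^{-l}\eps_0)$. Proposition \ref{step} then gives the bound $2^{-l-1}\eps_0$ for $j_{l+1}\le j\le K_i-l-1$. Letting $i\to\infty$, we find
\begin{equation}\label{asym}
e(u_{A_j},\psi_{A_j})\to0,\qquad A_j^{-1}A_{j-1}\to D_\theta\qquad\text{as }j\to\infty.
\end{equation}
This is the first item of the theorem, with $h_j=h_{\psi_{A_j}}$.

\subsection{Proof of Theorem \ref{thm2}: the volume ratio}
Let $\rho$ be smooth, and let $g$ be the metric just constructed. Put $g_j=t_jA_j^*g$, and let $d_j$ be the $g_j$-distance from $0$. Along a subsequence $h_j\to h$. The potentials $v_j=u_{A_j}-q_j$ converge uniformly on $\B$ to $V=V_h$, and the volume forms converge to $\mu_h$ in $L^1(\B)$. Since $t_j\to0$, we have $\operatorname{vol}_{g_j}\{d_j<r\}\to\Theta|\B|r^{2n}$ for each $r$.

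\emph{Lower bound.} The Euclidean gradient of $d_j$ satisfies $|\nabla d_j|^2\le C\tr_{\omega_{euc}}dd^cv_j$, and this is bounded in $L^1(\B)$. By the Poincar\'e inequality and \eqref{nest},
\[
\av_\B d_j\le C+\av_{A_j^{-1}A_{j-1}\B}d_j\le C+\tfrac12\av_\B d_{j-1}.
\]
So the $d_j$ are bounded in $W^{1,2}(\B)$. We may assume that they converge weakly, and almost everywhere, to a function $d$. The mean of $d_j$ over $A_j^{-1}A_{j-l}\B$ is at most $C2^{-l}$. By \eqref{asym}, $\av_\B(d\circ D_{\theta^l})\le C2^{-l}$.

Let $Z=c^{-1}\sum x_i\partial_{x_i}+\sum y_i\partial_{y_i}$, so that $Z+\bar Z$ generates $D_\lambda$ and $ZV=V$. Then
\[
|(Z+\bar Z)d_j|^2\le|Z+\bar Z|^2_{g_j}=Z\bar Zv_j\longrightarrow Z\bar ZV=V
\]
in the sense of distributions. By weak lower semicontinuity, $|(Z+\bar Z)d|\le V^{1/2}$. Integrating along the orbits of $D_\lambda$ gives $d\le d\circ D_{\theta^l}+V^{1/2}$ almost everywhere, and so $d\le V^{1/2}$. For $r^2<a_0$, Fatou's lemma gives $\Theta|\B|r^{2n}\ge\mu_h\{V<r^2\}$. By \eqref{cone}, $\Theta\ge c^k$.

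\emph{Upper bound.} By Cheeger--Colding theory \cite{ChC,ChC3}, a subsequence of $(\C^n,g_j,0)$ converges to a metric cone with vertex $o$ and radius function $d_o$. By \eqref{lower}, the ball $\{d_j<2r\}$ lies in $\B$ for a fixed small $r$. There $v_j$ is bounded and has Riemannian Laplacian $4n$. By the Cheng--Yau gradient estimate, a subsequence of the $v_j$ converges to a solution $v_\infty$ of the same equation on the cone, with $v_\infty(o)=0$.

The function $v_\infty-d_o^2$ is harmonic and vanishes at the vertex. So it has mean zero on balls centred at $o$. Therefore the $g_j$-mean of $v_j$ on $\{d_j<r\}$ tends to $nr^2/(n+1)$.

Define $r'$ by $\Theta r^{2n}=c^k(r')^{2n}$. Among sets of $\mu_h$-measure $c^k|\B|(r')^{2n}$, the mean of $V$ is smallest on $\{V<(r')^2\}$, where it equals $n(r')^2/(n+1)$. Hence $r'\le r$, that is, $\Theta\le c^k$. \qed

\section{Applications and sharpness}\label{apps}

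\subsection{Proof of Theorem \ref{thm1}}
If $\gamma=0$ then $\psi$ is constant and a flat metric is a solution. If $0<\gamma<1$, Lemma \ref{tangent} provides a line on which $\psi$ has full growth. By Proposition \ref{criterion}, $\rho$ is stable along this line. Apply Theorem \ref{thm2} with $k=1$. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $d_l=\deg P_l$, and suppose that none of the top degree parts vanishes identically on $\Pi$. For admissible $A$, the polynomial $P_{l,A}=R^{-d_l}P_l\circ A$ converges as $R\to\infty$ to the restriction to $\Pi$ of the top degree part of $P_l$. So the only tangent potential is $h|_\Pi$, up to a constant. Thus $\rho$ is stable in case (c). By Proposition \ref{criterion}, it is stable along a generic line in case (a), and along a generic $2$-plane in case (b).

To control the metric near the hypersurface, we run the construction with
\[
\psi^i=\sum_l(1-\beta_l)\log(|P_l|^2+1/i).
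\]
These functions have all the properties listed in Subsection \ref{approx}. For $A=A^i_j$ set
\[
\epsilon_l=R^{-2d_l}/i,\qquad\alpha_l=(|P_{l,A}|^2+\epsilon_l)^{\beta_l-1}\sqrt{-1}\,dP_{l,A}\wedge d\overline{P_{l,A}} .
\]
The form $(1-\beta_l)dd^c\log(|P_{l,A}|^2+\epsilon_l)$ is a non-negative multiple of $\alpha_l$, and it is at most $\Ric(\omega_j)$. So the Bochner formula for the holomorphic form $dP_{l,A}$ shows that $\log\tr_{\omega_j}\alpha_l$ is subharmonic. Hence so is
\[
\tilde f_j=\log\tr_{\omega_j}\Big(\omega_{euc}+\sum_l\alpha_l\Big).
\]
Moreover $\beta_l^2\alpha_l\le dd^c(|P_{l,A}|^2+\epsilon_l)^{\beta_l}$, and this potential is uniformly bounded on $2\B$. So CLN bounds $\int_\B(\tilde f_j)_+$. Between consecutive levels, $\alpha_l$ changes by pull-back and a fixed factor. At level $K-1$ it is at most $e^{C_iK}\omega_{euc}$.

The proof of Proposition \ref{C2} therefore applies to $\tilde f_j$, with constants that now depend on the $P_l$ and $\beta_l$. In the limit, on each compact set,
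\[
dd^cu\ge C^{-1}\Big(\omega_{euc}+\sum_l|P_l|^{2\beta_l-2}\sqrt{-1}\,dP_l\wedge d\overline{P_l}\Big).
\]
Near a simple normal crossing point the right hand side is uniformly equivalent to the flat model. The volume forms of $dd^cu$ and of the model are comparable, so the reverse inequality holds as well. \qed

\subsection{Proof of Theorem \ref{thm3}}
If $\gamma<k$, then $\psi$ has full growth on $\C^k$, and $\hat h$ is bounded for every tangent potential. Proposition \ref{criterion} and Theorem \ref{thm2} give the metric.

Suppose that $\gamma\ge k$, and that $\omega$ is complete, with $\Ric(\omega)=dd^c\psi$ and Euclidean volume growth. Taking a product with $\C$, we may assume that $n\ge2$. Put $\ell=\log(1+|x|^2)$, and add a constant to $\psi$ so that $\psi\ge k\ell\ge0$. Let $B_r$ denote the geodesic balls about a point $o$, and write $\Delta=\Delta_\omega$.

We first bound the growth of $\ell$. The function $\Delta\psi\ge0$ is a multiple of the scalar curvature. On a complete K\"ahler manifold with $\Ric\ge0$ and Euclidean volume growth, the integral of the scalar curvature over $B_r$ is at most $Cr^{2n-2}$. This is \cite[Theorem 1.1]{JL} after scaling; the polarized case is due to \cite{LS}. The Green's function is at most $C\operatorname{dist}^{2-2n}$ \cite{Li}. So the harmonic function on $B_{4R}$ with the boundary values of $\psi$ is at most $C\log R$ at $o$, for $R\ge2$. It majorizes $\psi\geq0$, and Harnack's inequality gives
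\begin{equation}\label{loggrowth}
\ell\le C\log R\quad\text{on }B_{2R}.
\end{equation}

Next let $\alpha=dx_1\wedge\dots\wedge dx_k$. The Bochner formula bounds $\Delta\log|\alpha|^2_\omega$ from below by the trace of the Ricci form over the orthogonal complement of $\ker dx$. The Ricci form vanishes on $\ker dx$, so this trace is $\Delta\psi$. Hence the positive function
\[
J=\big(|\alpha|_\omega^2\,e^{-\psi}\big)^{1/k}
\]
has subharmonic logarithm, and so is subharmonic. On the other hand,
\[
dd^c(1+\ell)^2\ge2\big(dd^c\ell+i\partial\ell\wedge\bar\partial\ell\big)=2e^{-\ell}dd^c|x|^2 .
\]
By the arithmetic--geometric mean inequality and $\psi\ge k\ell$, this gives $J\le\Delta(1+\ell)^2$.

Integrate against a cutoff which is $1$ on $B_R$, is supported in $B_{2R}$, and has Laplacian $O(R^{-2})$ \cite{ChC}. By \eqref{loggrowth} and the mean value inequality for subharmonic functions \cite{Li},
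\[
J(o)\le C\av_{B_R}J\le CR^{-2}(\log R)^2 .
\]
Letting $R\to\infty$ gives $J(o)=0$, a contradiction. \qed

\end{document}
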